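\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bp}{\mathbf p}

\begin{document}

\title[Non-quantized blowup and failure of soliton resolution]{Non-quantized blowup and failure of soliton resolution just above the minimal mass for the one dimensional mass-critical nonlinear Schr\"odinger equation}
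\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to the mass of the ground state $Q$, every solution of the focusing mass-critical nonlinear Schr\"odinger equation on the line scatters, is a soliton, or is a pseudo-conformal transform of a soliton. We show that a description by solitons and free radiation fails arbitrarily close above this mass. For every small $m>0$ we construct a forward global solution, bounded in $H^1$, which splits into a soliton, an arbitrarily small free wave, and a third wave of mass $m$ that is neither. We also obtain finite time blowup solutions in $H^\sigma$, $\sigma>0$ small, which concentrate exactly the mass $M(Q)+m$. Hence the Merle--Rapha\"el quantization theorem does not extend to the critical space. The third wave is a nonlinear Airy state pushed ahead of a slowly accelerating soliton. The main difficulty is the scaling instability of the soliton, which we control by adding and removing mass through a resonant three-wave interaction.
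\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This article concerns the focusing mass-critical nonlinear Schr\"odinger equation (NLS) on the line,
\begin{equation}\label{NLS}
i\partial_tu+\partial_x^2u=-f(u),\qquad f(u)=|u|^4u .
\end{equation}
Its symmetries are scaling, translations, phase rotations, Galilean boosts and the pseudo-conformal transformation
\begin{equation}\label{pc}
\tilde u(t,x)=|t|^{-1/2}e^{ix^2/4t}\,u\big(-1/t,\;x/|t|\big),\qquad t<0 .
\end{equation}
The mass $M(u)=\int|u|^2$ is conserved by the flow and by all the symmetries. Up to symmetries, the only solitary wave is $e^{it}Q$, where
\[
Q(x)=3^{1/4}\operatorname{sech}^{1/2}(2x),\qquad Q''-Q+Q^5=0 .
\]
The following notion of resolution allows arbitrary modulation parameters.

\begin{definition}\label{def}
A forward global solution $u$ resolves into solitons along $t_n\to\infty$ if
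\[
u(t_n)=e^{it_n\partial_x^2}\psi+\sum_{j=1}^JS^j_n+o_{L^2}(1),
\]
where $\psi\in L^2$, $J\ge0$, each $S_n^j$ is the image of $Q$ under symmetries, $e^{-it_n\partial_x^2}S^j_n\rightharpoonup0$, and $\int S^j_n\overline{S^k_n}\to0$ for $j\ne k$.
\end{definition}

\subsection{On the mass-critical NLS at and above the minimal mass}
B. Dodson \cite{D1} proved that all $L^2$ solutions with $M(u)<M(Q)$ scatter. At $M(u)=M(Q)$, F. Merle \cite{M} classified the $H^1$ solutions that blow up in finite time. Dodson \cite{D3,D4} then showed, in dimensions $1\le d\le15$, that the soliton and its pseudo-conformal transform are the only non-scattering $L^2$ solutions of this mass. X. Cheng, Z. Ma and J. Zheng \cite{CMZ} obtained the same classification for a coupled cubic system on $\R^2$. These theorems are the first cases of the soliton resolution conjecture \cite{S,T}, whose next case for \eqref{NLS} reads as follows.

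\begin{conjecture}[Soliton resolution near the minimal mass]\label{conj}
There is $\delta_0>0$ such that every forward global solution with $M(u)<M(Q)+\delta_0$ resolves into solitons.
\end{conjecture}

There is good evidence for it. F. Merle and P. Rapha\"el \cite{MR} proved that an $H^1$ solution in this mass range which blows up at a finite time $T$ satisfies
\begin{equation}\label{quant}
|u(t)|^2\rightharpoonup M(Q)\,\delta_{x_*}+|u^*|^2\quad\text{as }t\to T,
\end{equation}
and that $u(t)$ minus a modulated ground state converges in $L^2$. By \eqref{pc}, Conjecture \ref{conj} therefore holds for $H^1$ data of finite variance. For $L^2$ data, C. Fan \cite{F} (with symmetry) and Dodson \cite{D2} (without) showed that a non-scattering solution in this mass range converges weakly to $Q$, modulo symmetries, along a sequence of times.

\subsection{On soliton resolution for related models}
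For mass-supercritical and energy-subcritical NLS in dimensions $d\ge5$, T. Tao \cite{T} proved that every solution bounded in $H^1$ is asymptotically a free wave plus finitely many pieces that are compact modulo translations. On the line, scattering to a supercritical soliton was proved for localized data in \cite{KS1} and for even $H^1$ data in \cite{Cu}. The survey \cite{CM1} lists scattering around a moving soliton in $H^1$ as an open problem in dimensions one and two. For the energy-critical wave equation, X. Chen, J. Holmer and S. Shen \cite{CHS} recently used incoming wave packets to keep the shape of a soliton from converging. Their solution is still asymptotic to a stationary state plus a free wave at each late time.

\subsection{Main results}
For small $m>0$, let $\varphi=\varphi_m$ be the ground state of the nonlinear Airy problem
\begin{equation}\label{airy}
-\varphi''+Y\varphi-\varphi^5=E_0\varphi\quad(Y>0),\qquad\varphi(0)=0,\qquad\|\varphi\|_{L^2}^2=m,
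\end{equation}
extended by zero to $Y<0$; see Subsection \ref{ss:trap}. We fix $\alpha=0.499$ and set
\[
\ell=t^\alpha,\qquad g=\ell^{-3},\qquad v_0=-\int_t^\infty g,\qquad z_0=2\int_0^tv_0=-\frac{2\,t^{2-3\alpha}}{(3\alpha-1)(2-3\alpha)} .
\]

\begin{theorem}[A third type of asymptotic state]\label{main}
There is $m_0\in(0,M(Q))$ with the following property. For all $0<m<m_0$ and $\delta>0$ there exist $T_0$, a solution $u\in C([T_0,\infty);H^1)$ of \eqref{NLS}, a function $u_+$ with $\|u_+\|_{H^1}\le\delta$, and real functions $\gamma_1,\gamma_2$ such that
\begin{equation}\label{decomp}
u(t,x)=e^{i\gamma_1(t)}Q(x-z_0(t))+\frac{e^{i\gamma_2(t)+iv_0(t)x}}{t^{\alpha/2}}\,\varphi_m\Big(\frac{x-z_0(t)}{t^\alpha}\Big)+e^{it\partial_x^2}u_++r(t,x),
\end{equation}
where $\sup_t\|r(t)\|_{H^1}\le\delta$ and $\|r(t)\|_{H^1}\to0$ as $t\to\infty$. Moreover $|x|^\sigma u(t)\in L^2$ for $0\le\sigma<1/100$.
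\end{theorem}

\begin{theorem}[Failure of soliton resolution]\label{fail}
For every $\delta_0>0$ there is a forward global solution of \eqref{NLS}, bounded in $H^1$ and with $M(u)<M(Q)+\delta_0$, which does not resolve into solitons along any sequence of times. Thus Conjecture \ref{conj} is false, and $M(Q)$ is the largest mass up to which every forward global solution resolves.
\end{theorem}

\begin{theorem}[The blowup mass is not quantized]\label{blow}
For all $0<m<m_0$ and $\delta>0$ there is a solution $\tilde u$ of \eqref{NLS} on an interval $[-T,0)$, with values in $H^\sigma$ for every $\sigma<1/100$, such that
\[
|\tilde u(t)|^2\rightharpoonup\big(M(Q)+m\big)\delta_{x=0}+|u^*|^2\quad\text{as }t\to0^-,
\]
where $\|u^*\|_{L^2}\le\delta$ and $M(\tilde u)=M(Q)+m+M(u^*)$.
\end{theorem}

\begin{remark}
The construction uses that a soliton on the line reflects slow waves. It does not apply in dimension two, and we do not settle the corresponding question for the system in \cite{CMZ}. Our solutions are special, so they do not contradict versions of the conjecture restricted to generic data.
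\end{remark}

\subsection{Summary of the proof}
We first describe the construction informally.

\subsubsection{The trapped wave}
The operator linearized at $Q$ has no threshold resonance, so slow waves see the soliton as a Dirichlet wall. If the wall has acceleration $g$, such waves also feel the potential $gy$, which binds them at the scale $\ell=g^{-1/3}$. This is the quantum bouncer \cite{G}. Since $\int g\,dt<\infty$, finite mass suffices to produce the acceleration. Since $\ell^2\ll t$, the bound state follows $g$ adiabatically. Slowly widening bound states also underlie D. Yafaev's counterexamples to asymptotic completeness in linear scattering \cite{Y}.

\subsubsection{Control of the soliton}
We push the soliton with small wave packets. A packet of amplitude $A$ changes its velocity by a multiple of $A^2$; such quadratic impulses are also the tool of \cite{CHS}. At the critical power this is not enough. The waves act on the scale $\lambda$, and $\ddot\lambda$ is also driven by the difference between the mass of the soliton and $M(Q)$. We prove that a suitably corrected mass changes only at cubic order, and that the cubic coefficient is nonzero for some packet. Five packets in each of a sequence of time windows then reset the position, the velocity, $\lambda$, $\dot\lambda$ and the mass.

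\subsubsection{A priori estimate of the remainder}
The remainder is constructed from $t=\infty$. The potential created by the trapped wave has size $m^2\ell^{-2}\gg1/t$, so Gronwall's inequality would lose more than any power of $t$. We remove its effect by a second normal form. Local decay comes from a virial inequality in the style of \cite{KMM}, combined with linear decay as in \cite{CM2}.

\medskip
\textbf{Organization of the paper.} Section \ref{s:red} deduces Theorems \ref{fail} and \ref{blow} from Theorem \ref{main}. Section \ref{s:mod} contains the modulation analysis, Section \ref{s:app} the approximate solution, and Section \ref{s:lin} the a priori estimate. Theorem \ref{main} is proved in Section \ref{s:proof}.

\subsection{Notation and Preliminaries}
We use the real inner product $\la\phi,\psi\ra=\Re\int\phi\bar\psi$, and operators are real-linear. A norm without subscript is that of $L^2$. Let $\la y\ra=(1+y^2)^{1/2}$ and $\Lambda=\frac12+y\partial_y$. Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and put $\chi_\pm=(1-\chi)1_{\pm y>0}$. Set
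\[
\|\phi\|_{\loc}=\|\la y\ra^{-4}\phi\|_{H^1},\qquad\|\phi\|_*=\|\la y\ra^4\phi\|_{H^1}.
\]
With time norms taken over $[T,\infty)$, define
\[
\|\eta\|_{\cX(T)}=\|\eta\|_{L^\infty_tH^1}+\big\|\|\eta\|_\loc\big\|_{L^2_t},\qquad
\|F\|_{\cY(T)}=\inf_{F=F_1+F_2}\Big(\|F_1\|_{L^1_tH^1}+\big\|\|F_2\|_*\big\|_{L^2_t}\Big).
\]
Put $\|\eta\|_{\cX_\kappa}=\sup_{T\ge T_0}T^\kappa\|\eta\|_{\cX(T)}$, and define $\cY_\kappa$ in the same way. We fix $m$ first and take $T_0$ large last. Implicit constants do not depend on $T_0$, and $o(1)$ refers to $T_0\to\infty$. Constants may depend on $m$, except in Lemmas \ref{l:K2} and \ref{l:core}.

\section{Theorem \ref{main} implying Theorems \ref{fail} and \ref{blow}}\label{s:red}

\begin{proof}[Proof of Theorem \ref{fail}]
Call the first two terms of \eqref{decomp} $S_1$ and $S_2$. They are asymptotically orthogonal because $\|S_2\|_\infty\to0$. We have $e^{-it\partial_x^2}S_1\rightharpoonup0$ by dispersion, and $e^{-it\partial_x^2}S_2\rightharpoonup0$ because $\widehat S_2$ concentrates at the origin. Hence
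\[
e^{-it\partial_x^2}u(t)\rightharpoonup u_+,\qquad M(u)=M(Q)+m+M(u_+).
\]
A resolution as in Definition \ref{def} would give $\psi=u_+$ and $M(u)-M(u_+)=JM(Q)$. This is impossible for $0<m<M(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
Apply \eqref{pc} to \eqref{decomp}. The free wave becomes a free wave $e^{it\partial_x^2}u^*$ with $\|u^*\|=\|u_+\|$. The images of $S_1$ and $S_2$ are centered at distance $O(|t|^{3\alpha-1})$ from the origin and have widths $|t|$ and $|t|^{1-\alpha}$. This gives the limit. Multiplication by $e^{icx^2}$ is bounded on $H^\sigma\cap\la x\ra^{-\sigma}L^2$ for $\sigma=0$ and $\sigma=1$, hence for $0\le\sigma\le1$. This gives the regularity.
\end{proof}

\section{Modulation analysis}\label{s:mod}

\subsection{The linearized operator}
Let
\[
V\epsilon=Q^4(3\epsilon+2\bar\epsilon),\qquad L=-\partial_y^2+1-V,\qquad\cL=-iL .
\]
The generalized kernel $\mathcal N$ of $\cL$ is spanned by the Schwartz functions
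\[
Z_1=-iQ,\quad Z_2=-iyQ,\quad Z_3=Q',\quad Z_4=\Lambda Q,\quad Z_5=-\tfrac i4y^2Q,\quad Z_6,
\]
where $Z_6$ is real and even with $LZ_6=y^2Q/4$. One has
\[
\cL Z_6=Z_5,\qquad\cL Z_5=Z_4,\qquad d_0:=2\la Q,Z_6\ra=\tfrac14\|yQ\|^2 .
\]
Let $P_d\phi=\sum_kc_k(\phi)Z_k$ be the projection onto $\mathcal N$ along $(i\mathcal N)^\perp$, and let $P_c=1-P_d$. Note that $d_0c_6(\phi)=2\la Q,\phi\ra$.

If $\mathsf h(t)$ is a complex multiple of $e^{-i(1+k^2)t}$, then $\mathsf h\xi_1+\overline{\mathsf h\xi_2}$ solves $\partial_t\Phi=\cL\Phi$ provided that
\begin{equation}\label{ode}
-\xi_1''-k^2\xi_1=G_1:=Q^4(3\xi_1+2\xi_2),\qquad-\xi_2''+(2+k^2)\xi_2=G_2:=Q^4(2\xi_1+3\xi_2).
\end{equation}
We use the following known facts. The description of $\mathcal N$ and (2) are due to M. I. Weinstein \cite{W}. For (1) and (3) see \cite{P}, \cite{KS1} and \cite[Section 2]{KS2}.

\begin{theorem}[\cite{W,P,KS1,KS2}]\label{known}
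\begin{enumerate}
\item The complexification of $\cL$ has spectrum $\{0\}\cup\{i\tau:\tau\in\R,\ |\tau|\ge1\}$. Its only eigenvalue is $0$, with Riesz projection $P_d$. For $k=0$, \eqref{ode} has no nonzero bounded solution.
\item $\la L\phi,\phi\ra\gtrsim\|\phi\|_{H^1}^2$ whenever $P_d\phi=0$.
\item $\|e^{t\cL}P_c\phi\|\lesssim\|\phi\|$ and $\|\la y\ra^{-1}e^{t\cL}P_c\phi\|_\infty\lesssim|t|^{-3/2}\|\la y\ra\phi\|_{L^1}$.
\end{enumerate}
\end{theorem}

The linear flow conserves the mass up to a localized correction. This is a form of the comparison of spectral projections used in \cite{BS}.

\begin{lemma}\label{l:K}
Let $\mathcal J=-\frac1\pi\,\mathrm{p.v.}\!\int_\R(\cL-\tau)^{-1}P_c\,d\tau$ and $K=1-i\mathcal J$. Then $K$ is symmetric, $K=1$ on $\mathcal N$, and
\[
\la K\epsilon,\cL\epsilon\ra=\la\epsilon,iV\epsilon\ra\qquad\text{for }\epsilon\in H^1 .
\]
For every $N$, the operators $\la y\ra^NK:L^2\to H^1$ and $\la y\ra^NK\la y\ra^N:L^2\to L^2$ are bounded.
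\end{lemma}

\begin{proof}
Put $\mathcal R(\tau)=(\cL-\tau)^{-1}P_c$, which has norm $O(\la\tau\ra^{-1})$. Since $i\cL$ is symmetric, $(i\mathcal R(\tau))^*=i\mathcal R(-\tau)$. So $i\mathcal J$ is symmetric. As $\mathcal J$ commutes with $\cL$,
\[
\la i\mathcal J\epsilon,\cL\epsilon\ra=\la\epsilon,i\cL\mathcal J\epsilon\ra=\la i\cL\epsilon,\mathcal J\epsilon\ra=-\la\cL\epsilon,i\mathcal J\epsilon\ra .
\]
This quantity therefore vanishes, which is the stated identity.

Let $\mathcal R_0(\tau)=(i(\partial_y^2-1)-\tau)^{-1}$. Then $-\frac i\pi\,\mathrm{p.v.}\!\int\mathcal R_0=1$, and the resolvent identity gives
\begin{equation}\label{Kform}
K=P_d-\frac i\pi\int_\R\mathcal R_0(\tau)\,iV\,\mathcal R(\tau)\,d\tau .
\end{equation}
Since $\|\la y\ra^N\mathcal R_0\phi\|_{H^1}\lesssim\la\tau\ra^{-1/2}\|\la y\ra^N\phi\|$, the first bound follows. The second follows by symmetry and interpolation.
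\end{proof}

\subsection{The modulation equations}
Let $\gamma_0=\int_0^tv_0^2$ and
\[
\mathcal G(t)U(x)=e^{i\gamma_0+iv_0(x-z_0)}U(x-z_0).
\]
Let $\gamma$ be a Lipschitz function and write $\dot\gamma=1+\theta$. Then $u=e^{i\gamma}\mathcal GU$ solves \eqref{NLS} if and only if
\[
\cD U=if(U),\qquad\text{where }\cD=\partial_t-i(\partial_y^2-1-\theta-gy).
\]
For $\cT\phi(y)=\lambda^{-1/2}e^{iv(y-z)}\phi((y-z)/\lambda)$, with parameters depending on time, a computation gives
\begin{equation}\label{conjT}
\cD\cT\phi=\lambda^{-2}\cT\big[\lambda^2\partial_t\phi-i(\phi''-\phi)-\cB\phi\big],\qquad\cB=-i\omega_1-i\omega_2y+\omega_3\partial_y+\omega_4\Lambda,
\end{equation}
when the $\omega_k$ are related to the parameters by
\begin{equation}\label{kin}
\dot z=2v+\frac{\omega_3}\lambda,\qquad\dot v=-g+\frac{\omega_2}{\lambda^3},\qquad\dot\lambda=\frac{\omega_4}\lambda,\qquad\dot\gamma=\frac{1+\omega_1}{\lambda^2}-gz+v^2+\frac{v\omega_3}\lambda .
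\end{equation}

Our unknowns are $\gamma$, the radiation $X(t)\in H^1$, and a vector $\bp=(z,v,\lambda-1,b,\tilde\mu)\in\R^5$. Suppose that $|\bp|$ and
\[
n:=\|X\|_\loc+|b|+|\tilde\mu|
\]
are small. We define the following functions of $(X,\bp)$. First,
\begin{equation}\label{eps}
e=\cT^{-1}X,\qquad\epsilon=bZ_5+\mu Z_6+e,\qquad\tilde\mu=\mu+d_0^{-1}\la K\epsilon,\epsilon\ra ,
\end{equation}
where the last relation determines $\mu=\tilde\mu+O(n^2)$. Next let
\[
R(\epsilon)=f(Q+\epsilon)-f(Q)-V\epsilon,\qquad G=\cB\epsilon+iR(\epsilon).
\]
We determine $\omega_1,\dots,\omega_4$ from the linear system
\begin{equation}\label{omega}
\omega_k+\delta_{k4}\,b+c_k(G)=0,\qquad1\le k\le4,
\end{equation}
whose matrix is close to the identity. Thus $|\omega|\lesssim|b|+n^2$ and $c_k(G)=O(n^2)$. Finally, put $\tilde V=iV+(1-\cL)P_d$ and
\[
\mathcal S=(\lambda^{-2}\cT\tilde V\cT^{-1}-\tilde V)X+\lambda^{-2}\cT\big[\cB(\epsilon-e)+i(R(\epsilon)-f(e))-P_dG\big].
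\]
Every monomial of $R(\epsilon)-f(e)$ is at least quadratic and has a Schwartz factor. Hence
\begin{equation}\label{Sbound}
\|\mathcal S\|_*\lesssim(|\bp|+n)\,n .
\end{equation}

\begin{proposition}\label{p:mod}
Let $X\in C([T_0,\infty);H^1)$ be bounded, with $n+|\bp|$ small. Assume \eqref{kin} and
\begin{gather}
\lambda^2\dot b=\mu+c_5(G),\qquad\lambda^2\dot{\tilde\mu}=\tfrac2{d_0}\big(\la K\epsilon,G\ra-\la\epsilon,iR(\epsilon)\ra\big),\label{bmu}\\
\cD X=\tilde VX+if(X)+\mathcal S.\label{Xeq}
\end{gather}
Then $u=e^{i\gamma}\mathcal G\cT(Q+\epsilon)$ solves \eqref{NLS}.
\end{proposition}

\begin{proof}
By \eqref{conjT} we must show that $\lambda^2\partial_t\epsilon=\cL\epsilon+\cB Q+G$. Equation \eqref{Xeq} reads
\[
\lambda^2\partial_te=\cL P_ce+P_de+P_cG .
\]
So $\lambda^2\partial_tP_de=P_de$, and $P_de=0$ because it is bounded. With \eqref{omega} and the equation for $b$, we get
\[
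\lambda^2\partial_t\epsilon=\cL\epsilon+\cB Q+G+\beta Z_6,\qquad\beta:=\lambda^2\dot\mu-c_6(G).
\]
It remains to show that $\beta=0$. The operator $\cB$ is skew-symmetric and $\cB Q\in\mathcal N$, so $\la Q,\cB\epsilon\ra+\la K\epsilon,\cB Q\ra=0$. Expanding $\la Q+\epsilon,if(Q+\epsilon)\ra=0$ and using Lemma \ref{l:K} gives $\la Q,iR\ra+\la K\epsilon,\cL\epsilon\ra=-\la\epsilon,iR\ra$. Differentiating \eqref{eps} therefore yields
\[
\lambda^2\dot{\tilde\mu}=\tfrac2{d_0}\big(\la K\epsilon,G\ra-\la\epsilon,iR\ra\big)+\beta\big(1+\tfrac2{d_0}\la K\epsilon,Z_6\ra\big).
\]
Comparison with \eqref{bmu} gives $\beta=0$.
\end{proof}

The quadratic part $R_2$ of $R$ is the gradient of
\[
H_3(\epsilon)=\int Q^3\big(\tfrac43(\Re\epsilon)^3+2|\epsilon|^2\Re\epsilon\big).
\]
The leading terms in the equations for $v$ and $\tilde\mu$ are
\begin{align*}
\cF(\epsilon)&=-\frac{2\la R_2(\epsilon),Q'\ra}{\|Q\|^2}=-\frac1{\|Q\|^2}\int(Q^4)'\big(5(\Re\epsilon)^2+(\Im\epsilon)^2\big),\\
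\cC(\epsilon)&=-\tfrac2{d_0}\la(1-K)\epsilon,iR_2(\epsilon)\ra=-\tfrac2{d_0}\la\mathcal J\epsilon,R_2(\epsilon)\ra .
\end{align*}
Indeed, $c_2(G)=2\la G,iQ'\ra/\|Q\|^2$, $\la\epsilon,if(\epsilon)\ra=0$, and
\[
\|\la y\ra^{-5}(\epsilon-X)\|+|\omega|\lesssim n_1:=|b|+|\tilde\mu|+(|\bp|+n)n .
\]
So the five equations for $\bp$ in \eqref{kin} and \eqref{bmu} take the form
\begin{equation}\label{peq}
\dot\bp=\mathsf N\bp+\mathbf r,\qquad\mathsf N\bp=(2v,\,0,\,-b,\,\tilde\mu,\,0),
\end{equation}
where $\mathbf r=\mathbf r(t,X,\bp)$ satisfies
\begin{equation}\label{rbounds}
\begin{gathered}
r_2=-g+\cF(X)+O(nn_1),\qquad r_5=\cC(X)+O(n^2n_1),\\
|r_1|\lesssim n^2,\qquad|r_3|\lesssim n^2+|\bp||b|,\qquad|r_4|\lesssim n^2+|\bp||\tilde\mu| .
\end{gathered}
\end{equation}

\section{The approximate solution}\label{s:app}

In this section and the next, $\theta$ is any measurable function with $|\theta(t)|\le t^{-0.3}$.

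\subsection{Wave packets}
A \emph{packet} is a solution of $\partial_t\Phi=\cL\Phi$ of the form
\[
\Phi(t)=\sum_\pm\chi_\pm e^{it(\partial_y^2-1)}\phi_\pm+Z(t),\qquad\widehat\phi_\pm\in C_c^\infty(\R\setminus\{0\}),\quad Z\text{ Schwartz on }\R^2 .
\]
We have $\|\Phi(t)\|_\loc\lesssim\la t\ra^{-4}$. Since $P_d\Phi$ is a polynomial in $t$, it vanishes.

\begin{proposition}[Transfer of momentum and of mass]\label{p:pack}
There are packets $\Phi_+$, $\Phi_-$ and $\Phi_\circ$ for which the pair $\big(\int_\R\cF(\Phi)\,dt,\int_\R\cC(\Phi)\,dt\big)$ equals $(1,0)$, $(-1,0)$ and $(0,1)$, respectively.
\end{proposition}

\begin{proof}
\textbf{Step 1: Construction of packets.} With $k'=\sqrt{2+k^2}$, consider the integral form of \eqref{ode},
\begin{equation}\label{LS}
\xi_1=e^{iky}+\tfrac i{2k}e^{ik|\cdot|}*G_1,\qquad\xi_2=\tfrac1{2k'}e^{-k'|\cdot|}*G_2 .
\end{equation}
The integral operator is compact on $e^{|y|}L^\infty$, analytic in $k$ near $(0,\infty)$, and of norm $O(1/k)$ for large real $k$. By the analytic Fredholm theorem, \eqref{LS} has a unique solution $\Xi=(\xi_1,\xi_2)$, analytic in $k$, outside a discrete subset $\Sigma$ of $(0,\infty)$. For large $k$ we have $\Xi=(e^{iky},0)+O_{L^\infty}(1/k)$. Modulo Schwartz functions depending smoothly on $k$, we have $\xi_2=0$ and
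\[
\xi_1=\chi_+\mathsf te^{iky}+\chi_-(e^{iky}+\mathsf re^{-iky}),\qquad\mathsf t=1+\tfrac i{2k}\int e^{-iky}G_1,\quad\mathsf r=\tfrac i{2k}\int e^{iky}G_1 .
\]
So each $a\in C_c^\infty((0,\infty)\setminus\Sigma)$ defines a packet
\[
\Phi[a]=\int\Big(a\,e^{-i(1+k^2)t}\xi_1+\overline{a\,e^{-i(1+k^2)t}\xi_2}\Big)dk .
\]
The operator $\cL$ multiplies $a$ by $-i(1+k^2)$. Hence $\mathcal J\Phi[a]=\Phi[-ia]$.

\textbf{Step 2: Momentum.} Let $N_k=\|e^{-|y|}\Xi\|_\infty$. Evaluating \eqref{LS} at $y=0$ gives $\frac i{2k}\int G_1=-1+O(N_k)$. Therefore
\[
\mathsf r=-1+O(N_k),\qquad\mathsf t=O(N_k),\qquad\|\Xi\|_\infty\lesssim1+N_k .
\]
If $N_k\ge c>0$ along a sequence $k\to0$, a subsequence of $\Xi/N_k$ converges to a nonzero bounded solution of \eqref{ode} with $k=0$. This contradicts Theorem \ref{known}. So $N_k\to0$.

Take $a\ne0$ supported near $k=0$. Since $\frac d{dt}\Im\int\bar\Phi\Phi_y=-\|Q\|^2\cF(\Phi)$, comparing the momenta at $t=\pm\infty$ gives
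\[
\|Q\|^2\int\cF(\Phi[a])\,dt=2\pi\int k\,(1-|\mathsf t|^2+|\mathsf r|^2)\,|a|^2\,dk>0 .
\]
The time frequencies of $\Phi[a]$ lie in $\pm(1,2)$, and no three of them sum to zero. So $\int\cC(\Phi[a])\,dt=0$. We take for $\Phi_+$ a multiple of $\Phi[a]$, and set $\Phi_-(t,y)=\Phi_+(t,-y)$.

\textbf{Step 3: Mass.} The functional $\cF$ vanishes on the even packets $\Phi^e[a](y)=\Phi[a](y)+\Phi[a](-y)$. Let $\overline H(a)=\int H_3(\Phi^e[a])\,dt$. By Step 1,
\[
\int\cC\big(\Phi^e[e^{-i\vartheta}a]\big)dt=-\frac2{d_0}\frac d{d\vartheta}\overline H(e^{-i\vartheta}a).
\]
Since $\overline H(-a)=-\overline H(a)$, it suffices to prove that $\overline H\not\equiv0$.

Suppose that $\overline H\equiv0$. Let $\Phi_1=\Phi^e[a_1]$ be arbitrary, and let $\Phi_2=\Phi^e[a_2(\cdot-k)]$ with $0\ne a_2\in C_c^\infty(\R)$ and $k$ large. The part of $\int H_3(\Phi_1+\Phi_2)\,dt$ that is quadratic in $\Phi_2$ must vanish. It equals
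\begin{equation}\label{polar}
6\iint Q^3\,\Re\Phi_1\,|\Phi_2|^2+\Re\iint\Gamma\,\Phi_2^2
\end{equation}
for a Schwartz function $\Gamma(t,y)$ independent of $k$. By Plancherel's theorem in $t$,
\[
\Phi_2=e^{-i(1+k^2)t}\sum_\pm e^{\pm iky}\,\mathsf a(t,\pm y-2kt)+O_{L^\infty_yL^2_t}(k^{-3/2}),\qquad\mathsf a(t,x)=\int a_2(\kappa)e^{i\kappa x-i\kappa^2t}d\kappa .
\]
Multiply \eqref{polar} by $k$, substitute $t=s/2k$, and let $k\to\infty$. The oscillating terms disappear by the Riemann--Lebesgue lemma, and the limit is $6\|\mathsf a(0)\|^2\la Q^3,\Phi_1(0)\ra$. As $a_1$ is arbitrary,
\begin{equation}\label{orth}
\int Q^3(\xi_1+\xi_2)\,dy=0\qquad\text{for all }k\notin\Sigma .
\end{equation}

Now let $\phi=P_c(iQ^3)$ and $\Phi(t)=e^{t\cL}\phi$. We have $\phi\ne0$ because $iQ^3\notin\mathcal N$. By Theorem \ref{known}(3), for $\nu>0$ the pair $\int e^{i\nu t}(\Phi,\bar\Phi)\,dt$ is a solution of \eqref{ode}, with $k^2=\nu-1$, of at most linear growth. If $\nu<1$, it decays exponentially, so it vanishes by Theorem \ref{known}(1). If $\nu>1$ and $k\notin\Sigma$, it solves \eqref{LS} with $e^{iky}$ replaced by a combination of $e^{\pm iky}$, so it is a combination of $\Xi(\pm y)$. By \eqref{orth}, the Fourier transform of the real function $\la Q^3,\Phi(t)\ra$ vanishes almost everywhere. Differentiating this function at $t=0$ gives
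\[
0=\la Q^3,\cL\phi\ra=\la iQ^3,L\phi\ra=\la\phi,L\phi\ra ,
\]
which contradicts Theorem \ref{known}(2).
\end{proof}

The propagator of $\cD$ is $\mathcal U(t,s)=e^{i\gamma(s)-i\gamma(t)}\mathcal G(t)^{-1}e^{i(t-s)\partial^2}\mathcal G(s)$. We send a packet to meet the soliton at time $s$ by setting
\[
\Phi^s(t)=\sum_\pm\chi_\pm\mathcal U(t,s)\phi_\pm+Z(t-s).
\]

\begin{lemma}\label{l:transport}
For $s,t\ge T_0$ and $r=t-s$,
\begin{gather}
\|\Phi^s\|_{H^1}+\la r\ra^{1/2}\|\Phi^s\|_\infty+\la r\ra^{-1}\|y\Phi^s\|+\la r\ra^2\|\la y\ra^{-2}\Phi^s\|_{H^1}\lesssim1,\label{pk1}\\
\|\Phi^s(t)-\Phi(r)\|_\loc\lesssim s^{-0.1}\la r\ra^{-2},\qquad\|(\cD-\tilde V)\Phi^s\|_*\lesssim s^{-0.29}\la r\ra^{-2}.\label{pk2}
\end{gather}
\end{lemma}

\begin{proof}
For large $T_0$, $|v_0|$ is much smaller than the distance from $\operatorname{supp}\widehat\phi_\pm$ to the origin. Nonstationary phase in $|y|\le c|r|$, and the $H^2$ bound elsewhere, give $\|\la y\ra^{-N}\mathcal U(t,s)\phi_\pm\|_{H^2}\lesssim_N\la r\ra^{-N}$. With the standard bounds for the free flow this proves \eqref{pk1}.

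Let $E_\pm=\mathcal U(t,s)\phi_\pm-e^{ir(\partial_y^2-1)}\phi_\pm$. Duhamel's formula for the potential $\theta+gy$ gives $\|E_\pm\|_{H^2}\lesssim s^{-0.3}\la r\ra$ when $|r|\le s/2$, and this bound is trivial otherwise. Thus
\[
\|\la y\ra^{-N}E_\pm\|_{H^2}\lesssim_N\min\big(s^{-0.3}\la r\ra,\la r\ra^{-N}\big).
\]
The choice $N=4$ gives the first bound in \eqref{pk2}. Subtracting the equation of $\Phi$, we find
\[
(\cD-\tilde V)\Phi^s=-\sum_\pm\big(2i\chi_\pm'\partial_y+i\chi_\pm''+\tilde V\chi_\pm\big)E_\pm+i(\theta+gy)Z(r).
\]
All coefficients are Schwartz, so a large $N$ gives the second bound.
\end{proof}

\subsection{The trapped wave}\label{ss:trap}
The Dirichlet operator $-\partial_Y^2+Y$ on $(0,\infty)$ has simple eigenvalues, and its first gap exceeds $1$. Let $\phi_0$ be its normalized ground state. For small $m$, the implicit function theorem gives a solution $\varphi=\sqrt m(\phi_0+O(m^2))$ of \eqref{airy}. The operators
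\[
A_-=-\partial_Y^2+Y-E_0-\varphi^4,\qquad A_+=A_--4\varphi^4
\]
satisfy $A_-\varphi=0$, and $A_\pm\ge1$ as forms on the orthogonal complement of $\varphi$. The function $\varphi$, and solutions of $A_\pm\psi=F$ with $F$ Schwartz, are Schwartz on $[0,\infty)$.

Let $h=\ell\dot\ell=\alpha t^{-0.002}$, and note that $\ell^2\dot h$ is a multiple of $h^2$. If $w_0=\ell^{-1/2}e^{-i\Theta}\psi(t,y/\ell)$ and $\ell^2\dot\Theta=E$, then
\[
(i\partial_t+\partial_y^2-gy)w_0+f(w_0)=\ell^{-5/2}e^{-i\Theta}\mathcal E,
\]
where
\[
\mathcal E=i\ell^2\partial_t\psi-ih\Lambda\psi+\psi''-Y\psi+E\psi+f(\psi).
\]
We construct polynomials $\psi=\varphi+\sum_{k\ge1}h^k\psi_k$ and $E=E_0+\sum_{k\ge1}h^kE_k$, with $\psi_k(0)=0$ and $E_k\in\R$. Suppose that the terms of degree less than $k$ give
\[
\mathcal E=h^kF+O(h^{k+1}),\qquad\|\psi\|^2=m+ch^k+O(h^{k+1}).
\]
Since $\Im\int\mathcal E\bar\psi=\frac12\ell^2\frac d{dt}\|\psi\|^2=O(h^{k+1})$, the function $\Im F$ is orthogonal to $\varphi$. So we can solve
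\[
A_-\Im\psi_k=\Im F,\qquad A_+\Re\psi_k-E_k\varphi=\Re F,\qquad2\la\psi_k,\varphi\ra=-c,
\]
which completes the induction step. The first step is $\psi_1=\frac i4Y^2\varphi$, $E_1=0$. We stop when $\mathcal E=O(t^{-10})$, and set
\[
w=\chi_+e^{-i\gamma}w_0,\qquad\mathsf h=e^{-i\gamma}\partial_yw_0(t,0).
\]
Then $|\mathsf h|\lesssim\ell^{-3/2}$, $|\dot{\mathsf h}+i\dot\gamma\mathsf h|\lesssim\ell^{-7/2}$, and
\begin{equation}\label{wb}
|w|+\ell|w_y|\lesssim\ell^{-1/2}\la y/\ell\ra^{-10},\qquad|w|\lesssim\ell^{-3/2}|y| .
\end{equation}
Taylor's formula at $y=0$ gives
\begin{equation}\label{werr}
\begin{aligned}
\cD w-if(w)&=-i\mathsf h(\chi_+y)''+O_*(\ell^{-5/2})+O_{H^1}(\ell^{-3}),\\
\tilde Vw&=\tilde V(\mathsf h\chi_+y)+O_*(\ell^{-5/2}).
\end{aligned}
\end{equation}
We now correct the main error, which is located at the soliton.

\begin{lemma}\label{l:w1}
There is $w_1$ with $\|w_1\|_\infty+\|w_1\|_\loc\lesssim\ell^{-3/2}$ and $\|w_1\|_{H^1}\lesssim\ell^{-1}$, such that
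\[
\|(\cD-\tilde V)(w+w_1)-if(w)\|_{\cY_{0.497}}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Consider the four dimensional space of real solutions of \eqref{ode} with $k=0$. Since $Q^4=O(e^{-4|y|})$ and $4>2\sqrt2$, variation of constants shows that each solution has asymptotic coefficients along $(1,0)$, $(y,0)$ and $(0,e^{\pm\sqrt2y})$ at both ends. We impose three linear conditions: no exponential growth at either end, and no linear growth at $-\infty$. A nonzero solution exists, and by Theorem \ref{known}(1) it grows linearly at $+\infty$. After normalization, $\xi_1=\chi_+y+\xi_0$, where $\xi_0'$ and $\xi_2$ are Schwartz.

For $c\in\mathbb C$, the function $P_d(ce^{-it}\xi_1+\bar ce^{it}\xi_2)$ is a polynomial in $t$, so it vanishes. Put
\[
w_1=\mathsf h\,\xi_0\,\chi(y/\ell)+\bar{\mathsf h}\,\xi_2 .
\]
The size bounds are clear, and
\[
\cD w_1=-i\mathsf h\xi_0''+i\bar{\mathsf h}(2\xi_2-\xi_2'')+O_{H^1}(\ell^{-3})+O_*(t^{-0.3}\ell^{-3/2}).
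\]
Together with \eqref{werr}, the main terms add up to
\[
-i\mathsf h\xi_1''+i\bar{\mathsf h}(2\xi_2-\xi_2'')-iV(\mathsf h\xi_1+\bar{\mathsf h}\xi_2),
\]
which is zero by \eqref{ode}. The remaining terms are $O(T^{1-3\alpha})$ in $\cY(T)$.
\end{proof}

\section{A priori estimate for the remainder}\label{s:lin}

\begin{proposition}\label{p:lin}
Let $m$ be small and $T_0$ large. For $F\in\cY_{0.497}$, the equation
\begin{equation}\label{lin}
\cD\eta=\tilde V\eta+if'(w)\eta+F
\end{equation}
has a unique solution in $\cX_{0.4}$, and $\|\eta\|_{\cX_{0.493}}\lesssim\|F\|_{\cY_{0.497}}$.
\end{proposition}

The linear equations in this section are bounded perturbations of $\cD\eta=F$. They are well posed in $H^1$ and preserve the Schwartz class, which justifies the computations below.

\subsection{A normal form for the trapped wave}
For $\psi\ne0$ define the symmetric operators
\[
\mathsf T_\psi\eta=4|\psi|^2\psi\,\Re(\bar\psi\eta),\qquad\Pi_\psi\eta=\eta-\frac{\la\eta,\psi\ra}{\|\psi\|^2}\psi,\qquad W_\psi=|\psi|^4+\Pi_\psi\mathsf T_\psi\Pi_\psi .
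\]
Then $\mathsf T_\psi(i\psi)=0$ and
\begin{equation}\label{split}
f'(\psi)\eta=W_\psi\eta+\frac{\la\eta,\psi\ra}{\|\psi\|^2}\mathsf T_\psi\psi+\frac{\la\mathsf T_\psi\Pi_\psi\eta,\psi\ra}{\|\psi\|^2}\psi .
\end{equation}
On the half-line let $\mathcal A=-iA_-+i\Pi_\varphi\mathsf T_\varphi\Pi_\varphi$.

\begin{lemma}\label{l:K2}
There is a symmetric operator $K_\varphi$ on $L^2(0,\infty)$ with $\la K_\varphi\zeta,\mathcal A\zeta\ra=\la iW_\varphi\zeta,\zeta\ra$ for $\zeta\in H^1_0$, and
\[
\|\la Y\ra K_\varphi\zeta\|_{H^1}+\sup_{Y>0}Y^{-3/4}|K_\varphi\zeta(Y)|\lesssim m^2\|\zeta\| .
\]
\end{lemma}

\begin{proof}
The operator $\mathcal A$ vanishes on $\mathbb C\varphi$ and preserves its orthogonal complement. Set $K_\varphi=0$ on $\mathbb C\varphi$. On the complement, $A_-\ge1$ and $\mathcal V=i\Pi_\varphi\mathsf T_\varphi\Pi_\varphi$ satisfies $\|\la Y\ra\mathcal V\zeta\|\lesssim m^2\|\zeta\|$. So $\mathcal R_0=(-iA_--\tau)^{-1}$ and $\mathcal R=(\mathcal A-\tau)^{-1}$ have norm $O(\la\tau\ra^{-1})$ there. As in \eqref{Kform}, set
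\[
K_\varphi=1+\frac i\pi\,\mathrm{p.v.}\!\int\mathcal R\,d\tau=-\frac i\pi\int\mathcal R_0\mathcal V\mathcal R\,d\tau .
\]
The symmetry and the identity follow as in Lemma \ref{l:K}. The domain of $A_-$ lies in $H^2\cap H^1_0$, and $[A_-,Y]=-2\partial_Y$. This gives $\|\la Y\ra\mathcal R_0\phi\|_{H^{5/4}}\lesssim\la\tau\ra^{-3/8}\|\la Y\ra\phi\|$. The bounds follow, since $H^{5/4}\subset C^{3/4}$ and $K_\varphi\zeta(0)=0$.
\end{proof}

\subsection{The virial and energy inequalities}

\begin{lemma}\label{l:core}
Let $\eta\in\cX_{1/4}$ solve $\cD\eta=\tilde V\eta+iW_w\eta+F$. Then, for $T\ge T_0$,
\[
\|\eta\|_{\cX(T)}^2\lesssim\|F\|_{\cY(T)}^2+m^2\int_T^\infty\|\eta\|^2\,\frac{dt}t .
\]
Consequently, if $m$ is small, $\kappa\ge1/4$ and $\eta\in\cX_\kappa$, then $\|\eta\|_{\cX_\kappa}\lesssim\|F\|_{\cY_\kappa}$.
\end{lemma}

\begin{proof}
Write $W=W_w$, $\mathsf X=\|\eta\|_{\cX(T)}$, $\mathsf F=\|F\|_{\cY(T)}$, $\mathsf E=\sup_{t\ge T}\|\eta\|_{H^1}$ and $\mathsf n(t)=\|\la y\ra^{-2}\eta\|$. We argue on $[T,T']$ and omit the terms at $T'$, which vanish as $T'\to\infty$. The operator norm of $W$ is $O(\ell^{-2})$, which is $o(1)$ in $L^2_t$.

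\textbf{Step 1: The discrete part.} We have
\[
\partial_tP_d\eta=P_d\eta+P_d\big(F+iW\eta-i(\theta+gy)\eta\big).
\]
Integrating from infinity gives $\|P_d\eta\|_{L^2_t\cap L^\infty_t}\lesssim\mathsf F+o(1)\mathsf X$. Thus
\begin{equation}\label{lin2}
\partial_t\eta=\cL\eta+iW\eta-i(\theta+gy)\eta+F',\qquad\|F'\|_{\cY(T)}\lesssim\mathsf F+o(1)\mathsf X .
\end{equation}

\textbf{Step 2: A virial inequality.} Let $A=4^J$ be large, $\varrho=A/(A+\la y\ra)$, $\phi=\int_0^y\varrho^2$, and
\[
D(t)^2=\|\varrho\,\eta_y\|^2+\|\varrho\la y\ra^{-1}\eta\|^2\gtrsim\|\eta\|_\loc^2 .
\]
We differentiate $\Im\int\phi\,\bar\eta\,\eta_y$. The term $i\eta_{yy}$ contributes
\[
2\int\phi'|\eta_y|^2-\frac12\int\phi'''|\eta|^2=2\|(\varrho\eta)_y\|^2+\int(\log\varrho)''|\varrho\eta|^2\ge cD^2-C\mathsf n^2 .
\]
Here we used $(\log\varrho)''\ge-A^{-1}\la y\ra^{-3}$ and Hardy's inequality $\|\la y\ra^{-1}\psi\|\lesssim\|\psi'\|+\|\psi\|_{L^2(-1,1)}$. The term $iV\eta$ contributes $\int\phi\,(Q^4)'(5(\Re\eta)^2+(\Im\eta)^2)=O(\mathsf n^2)$. These constants do not depend on $A$. The term with $\theta$ contributes nothing, and the term with $gy$ contributes $-g\int\phi|\eta|^2$.

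The term $iW\eta$ contributes $-\la W\eta,(2\phi\partial_y+\phi')\eta\ra$. We use \eqref{split} and integrate by parts. The derivative falls on $f'(w)$, or else the operator $2\phi\partial_y+\phi'$ falls on $w$ or $\mathsf T_ww$. By \eqref{wb} the result is $O_A(\ell^{-3}\|\eta\|^2)$. Since $g=\ell^{-3}$ is integrable,
\begin{equation}\label{vir}
\int D^2\le C\int\mathsf n^2+C_A\big(\mathsf E^2+\mathsf F\mathsf X+o(1)\mathsf X^2\big).
\end{equation}

\textbf{Step 3: Local decay.} Let $B=2^j$ with $J\le j<2J$, and let $\chi_B=\chi(\cdot/B)$. For $\psi$ supported in $[-2B,2B]$, Theorem \ref{known}(3) gives
\[
\|\la y\ra^{-2}e^{t\cL}P_c\psi\|\lesssim\min\big(1,B^{3/2}|t|^{-3/2}\big)\|\psi\| .
\]
This kernel lies in $L^2_t$, and its $L^1_t$ norm is $O(B)$. Multiply \eqref{lin2} by $\chi_B$, and apply $P_c$, Duhamel's formula and Young's inequality. We obtain
\[
\|\la y\ra^{-2}P_c\chi_B\eta\|_{L^2_{t,y}}\lesssim B\,\|2\chi_B'\eta_y+\chi_B''\eta\|_{L^2_{t,y}}+C_A\big(\mathsf F+o(1)\mathsf X\big).
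\]
The squares of the first term on the right, summed over the $J$ values of $B$, are $O(\int D^2)$. We choose the $B$ for which this term is smallest. Also $\|\la y\ra^{-2}P_c(1-\chi_B)\eta\|\lesssim B^{-1}D$. With Step 1,
\[
\int\mathsf n^2\le\frac CJ\int D^2+C_A\big(\mathsf F^2+o(1)\mathsf X^2\big).
\]
Fixing $J$ large and using \eqref{vir}, we conclude that
\begin{equation}\label{XE}
\mathsf X\lesssim\mathsf E+\mathsf F .
\end{equation}

\textbf{Step 4: The energy.} We have $W=e^{-i\gamma}W_{\chi_+w_0}e^{i\gamma}$, and the operators $\partial_tW_{\chi_+w_0}$ and $gyW$ have norm $O(\ell^{-4})$. Hence $\la\dot W\eta,\eta\ra=2(1+\theta)\la W\eta,i\eta\ra+O(\ell^{-4}\|\eta\|^2)$, and \eqref{lin2} gives
\begin{equation}\label{en1}
\frac d{dt}\la(L-W)\eta,\eta\ra=2\la iW\eta,\eta\ra+2\la(L-W)\eta,F'\ra+O\big(|\theta|\mathsf n^2+g\|\eta\|_{H^1}^2\big).
\end{equation}
The first term on the right is not integrable, and we cancel it using Lemma \ref{l:K2}.

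Write $\phi^\sharp(Y)=\ell^{1/2}e^{i(\gamma+\Theta)}\phi(\ell Y)$ for $Y>0$, and let $\zeta=(\chi_+\eta)^\sharp$. For large $T_0$ we have $w^\sharp=\varphi+O(\sqrt m\,h)$ in $L^2\cap L^\infty$, because $\psi_1=\frac i4Y^2\varphi$. Also $(1-\chi_+)W$ has norm $O(\ell^{-3})$. It follows that
\begin{gather*}
\ell^2\la iW\eta,\eta\ra=\la iW_\varphi\zeta,\zeta\ra+O(m^2h\|\eta\|^2),\\
\ell^2\partial_t\zeta=\mathcal A\zeta+h\Lambda\zeta+O_{L^2}(h\|\eta\|)+\ell^2\big(\chi_+(F+\tilde V\eta)-2i\chi_+'\eta_y-i\chi_+''\eta\big)^\sharp .
\end{gather*}
Lemma \ref{l:K2} gives $|\la K_\varphi\zeta,\Lambda\zeta\ra|\lesssim m^2\|\eta\|^2$ and $|\la K_\varphi\zeta,\phi^\sharp\ra|\lesssim\ell^{-5/4}\|\eta\|\,\|\la y\ra^2\phi\|$. Since $h\ell^{-2}=\alpha/t$, for any splitting $F=F_1+F_2$ we get
\begin{equation}\label{en2}
\frac d{dt}\la K_\varphi\zeta,\zeta\ra=2\la iW\eta,\eta\ra+O\Big(\frac{m^2}t\|\eta\|^2+\|\eta\|\|F_1\|+\ell^{-5/4}\|\eta\|\big(\|\eta\|_\loc+\|F_2\|_*\big)\Big).
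\end{equation}
The function $\ell^{-5/4}$ is $o(1)$ in $L^2_t$. By Theorem \ref{known}(2), for small $m$,
\[
\la(L-W)\eta,\eta\ra-\la K_\varphi\zeta,\zeta\ra\ge c\|\eta\|_{H^1}^2-C\|P_d\eta\|^2 .
\]
Subtract \eqref{en2} from \eqref{en1} and integrate from infinity. This gives
\[
\mathsf E^2\lesssim\mathsf F^2+\mathsf F\mathsf X+o(1)\mathsf X^2+m^2\int_T^\infty\|\eta\|^2\frac{dt}t .
\]
Together with \eqref{XE}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lin}]
We must restore the two rank one terms in \eqref{split}. Each costs a factor $\int_T^{2T}\ell^{-2}\lesssim T^{0.002}$. Let $0.4\le\kappa\le0.497$, and let $\eta\in\cX_\kappa$ solve \eqref{lin}. By \eqref{wb} and \eqref{werr}, the following quantities are $O(T^{-1/5})$:
\[
\big\|\|w\|_\loc\big\|_{L^2(T,\infty)},\qquad\|\cD w-if(w)\|_{\cY(T)},\qquad\|E_w\|_{\cY(T)},
\]
where $E_w=(\cD-\tilde V-if'(w))(iw)$. Since $f'(w)(iw)=if(w)$,
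\[
\frac d{dt}\la\eta,w\ra=\la\tilde V\eta+F,w\ra+\la\eta,\cD w-if(w)\ra .
\]
Therefore
\begin{equation}\label{cw}
|\la\eta,w\ra(T)|\lesssim\|F\|_{\cY(T)}+T^{-1/5}\|\eta\|_{\cX(T)} .
\end{equation}
Define $\vartheta$ by $\dot\vartheta=\la\mathsf T_w\Pi_w\eta,w\ra/\|w\|^2$ and $\vartheta(\infty)=0$, and let $\tilde\eta=\eta-\vartheta\,iw$. Then $\mathsf Z=\|\tilde\eta\|_{\cX_{\kappa-0.002}}$ is finite. Because $\mathsf T_w\Pi_w(iw)=0$, we have $|\dot\vartheta|\lesssim\ell^{-2}\|\tilde\eta\|$, and so
\[
|\vartheta(T)|+\|\eta\|_{\cX(T)}\lesssim T^{-\kappa+0.004}\,\mathsf Z .
\]
By \eqref{split},
\[
\cD\tilde\eta=\tilde V\tilde\eta+iW_w\tilde\eta+F+i\frac{\la\eta,w\ra}{\|w\|^2}\mathsf T_ww-\vartheta E_w .
\]
Now $\|\mathsf T_ww\|_{H^1}\lesssim\ell^{-2}$, so Lemma \ref{l:core} and \eqref{cw} give $\mathsf Z\lesssim\|F\|_{\cY_\kappa}+T_0^{-0.19}\mathsf Z$. Hence $\|\eta\|_{\cX_{\kappa-0.004}}\lesssim\|F\|_{\cY_\kappa}$.

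With $\kappa=0.4$ this gives uniqueness. For existence, cut $F$ off at a time $T'$ and solve backward with $\eta=0$ for $t\ge T'$. Then apply the estimate with $\kappa=0.497$ and take a weak limit as $T'\to\infty$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{s:proof}

\subsection{The fixed point problem}
Let $t_0=T_0$ and
\[
\Delta_j=t_j^{0.55},\qquad t_{j+1}=t_j+\Delta_j,\qquad I_j=[t_j,t_{j+1}],\qquad a_j=t_j^{-0.47}.
\]
There are $O(T^{0.45})$ windows $I_j$ in $[T,2T]$. Hence
\begin{equation}\label{sums}
\sum_{t_j\ge T}a_j\lesssim T^{-0.02},\qquad\Big(\sum_{t_j\ge T}a_j^2\Big)^{1/2}\lesssim T^{-0.245}.
\end{equation}
Let $s_{j,i}=t_j+\frac i6\Delta_j$ for $1\le i\le5$. Given vectors $q_j\in[-1,1]^5$, put
\[
\Psi=\sum_ja_j\Big(\sum_{i=1}^2|q_{j,i}|^{1/2}\,\Phi^{s_{j,i}}_{\operatorname{sgn}q_{j,i}}+\sum_{i=3}^5q_{j,i}^{1/3}\,\Phi_\circ^{s_{j,i}}\Big).
\]
On $I_j$ we rescale $\bp$ by
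\[
\hat\bp=\Big(\frac z{\Delta_ja_j^2},\ \frac v{a_j^2},\ \frac{\lambda-1}{\Delta_j^2a_j^3},\ \frac b{\Delta_ja_j^3},\ \frac{\tilde\mu}{a_j^3}\Big).
\]
Let $\mathcal K$ be the set of $(\eta,\bp,\gamma,q)$, with $\eta(t,y)$ and $\bp(t)$ continuous and $\gamma$ Lipschitz, such that
\[
\|\eta\|_{\cX_{0.48}}\le1,\qquad|\hat\bp|\le C_1,\qquad\gamma(T_0)=0,\qquad|\dot\gamma-1|\le t^{-0.3},\qquad q_j\in[-1,1]^5 .
\]
The constant $C_1$ is fixed in Lemma \ref{l:window}. We use locally uniform convergence for the functions and the product topology for $q$. Then $\mathcal K$ is a nonempty closed convex subset of a Fr\'echet space. On $\mathcal K$ we have $|\bp|\lesssim t^{-0.31}$ and $|b|+|\tilde\mu|\lesssim t^{-0.86}$.

Given an element of $\mathcal K$, set
\[
X=w+w_1+\Psi+\eta,
\]
and compute $\omega$, $\mathcal S$ and $\mathbf r$ from $(X,\bp)$ as in Section \ref{s:mod}. We define its image $(\eta',\bp',\gamma',q')$ as follows.
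\begin{enumerate}
\item $\eta'$ is the solution of \eqref{lin} with source
\[
F=\mathcal S+if(X)-if'(w)\eta-(\cD-\tilde V)(w+w_1+\Psi).
\]
\item $\gamma'(T_0)=0$, and $\dot\gamma'$ is the right side of the last equation in \eqref{kin}.
\item On $I_j$, let $\bp_j$ solve $\dot\bp_j=\mathsf N\bp_j+\mathbf r$ with $\bp_j(t_j)=0$. Put
\[
\bp'(t)=\bp_j(t)-\frac{t-t_j}{\Delta_j}\,\bp_j(t_{j+1}),\qquad q_j'=q_j-\mathsf A^{-1}\hat\bp_j(t_{j+1}).
\]
\end{enumerate}
Here, with $\sigma_i=1-i/6$,
\[
\mathsf Aq=\Big(2\sum_{i\le2}\sigma_iq_i,\ \sum_{i\le2}q_i,\ -\frac12\sum_{i\ge3}\sigma_i^2q_i,\ \sum_{i\ge3}\sigma_iq_i,\ \sum_{i\ge3}q_i\Big).
\]
The matrix $\mathsf A$ is invertible, since it consists of two Vandermonde blocks.

\subsection{Invariance of $\mathcal K$}

\begin{lemma}\label{l:window}
For a suitable $C_1$ and large $T_0$, the components $\bp'$, $\gamma'$ and $q'$ satisfy the bounds defining $\mathcal K$. Moreover $\|n\|_{L^2\cap L^\infty(I_j)}\lesssim a_j$.
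\end{lemma}

\begin{proof}
On $I_j$, write $X=X_j+\tilde X$. Here $X_j$ is the $j$-th term of $\Psi$ with each $\Phi^s(t)$ replaced by $\Phi(t-s)$. We claim that $\|\tilde X\|_\loc$ is $o(a_j)$ in $L^2\cap L^\infty(I_j)$. The contributions are:
\begin{itemize}
\item $t_j^{-0.48}$ from $\eta$;
\item $O(\Delta_j^{1/2}\ell^{-3/2})=O(t_j^{-0.473})$ from $w+w_1$;
\item $O(t_j^{-0.1}a_j)$ from the packets of the window $I_j$, by \eqref{pk2};
\item $O(\Delta_j^{-3/2})$ from all other packets, by \eqref{pk1} and \eqref{sums}.
\end{itemize}
Also $|b|+|\tilde\mu|$ is $O(t_j^{-0.58})$ in $L^2\cap L^\infty(I_j)$. So in this norm $n=O(a_j)$ and $n_1=o(a_j)$.

Next, $\int_{I_j}g\lesssim t_j^{-0.947}=o(a_j^2)$, and $\Delta_ja_j=t_j^{0.08}\to\infty$. Hence \eqref{rbounds} gives, in $L^1(I_j)$,
\begin{gather*}
r_2=\cF(X_j)+o(a_j^2),\qquad r_5=\cC(X_j)+o(a_j^3),\\
r_1=o(\Delta_ja_j^2),\qquad r_3=o(\Delta_j^2a_j^3),\qquad r_4=o(\Delta_ja_j^3).
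\end{gather*}
The five packets in $X_j$ are separated in time by $\Delta_j/6$ and decay locally like $\la t-s_{j,i}\ra^{-4}$. So their cross terms are negligible.

In the variable $(t-t_j)/\Delta_j$, the function $\hat\bp_j$ solves the system with the same matrix $\mathsf N$. Up to $o(1)$ in $L^1$, its source consists of five bumps concentrating at the points $i/6$. By Proposition \ref{p:pack}, the integral of the $i$-th bump is $q_{j,i}$ times the second basis vector if $i\le2$, and $q_{j,i}$ times the fifth if $i\ge3$. Therefore
\[
\hat\bp_j(t_{j+1})=\mathsf Aq_j+o(1),\qquad\sup_{I_j}|\hat\bp_j|\le C_0+o(1),
\]
uniformly in $j$, where $C_0$ depends only on $\Phi_\pm$ and $\Phi_\circ$. Take $C_1=2C_0+1$. Then $|\hat\bp'|\le C_1$ and $q_j'=o(1)$. The path $\bp'$ is continuous, because it vanishes at each $t_j$. Finally, $|\dot\gamma'-1|\lesssim t^{-0.31}$.
\end{proof}

\begin{lemma}\label{l:source}
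We have $\|F\|_{\cY_{0.497}}\lesssim1$. Hence $\|\eta'\|_{\cX_{0.48}}\le1$ for large $T_0$.
\end{lemma}

\begin{proof}
By \eqref{Sbound}, Lemma \ref{l:window} and \eqref{sums}, $\|\mathcal S\|_{\cY(T)}\lesssim T^{-0.31-0.245}$. By \eqref{pk2}, the function $\|(\cD-\tilde V)\Psi\|_*$ is $O(t_j^{-0.29}a_j+\Delta_j^{-3/2})=O(t_j^{-0.29}a_j)$ in $L^2(I_j)$. So this term contributes $O(T^{-0.29-0.245})$.

In view of Lemma \ref{l:w1}, it remains to bound $f(X)-f(w)-f'(w)\eta$ in $L^1_tH^1$. By \eqref{pk1} and \eqref{sums}, we have $\|\Psi\|_{H^1}\lesssim1$, and on $I_j$
\[
\|\Psi\|_\infty\lesssim t^{-1/2}+a_j\Big(1+\sum_{1\le k\lesssim t/\Delta_j}(k\Delta_j)^{-1/2}\Big)\lesssim t^{-0.47}.
\]
So $d=X-w$ satisfies $\|d\|_{H^1}\lesssim1$ and $\|d\|_\infty\lesssim t^{-0.47}\le\ell^{-1/2}$. Expanding the polynomial $f$ and using \eqref{wb},
\[
\|f(X)-f(w)-f'(w)\eta\|_{H^1}\lesssim\ell^{-2}\big\|\la y/\ell\ra^{-2}(\Psi+w_1)\big\|_{H^1}+\ell^{-3/2}\|d\|_\infty\|\eta\|_{H^1}+\|d\|_\infty^4 .
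\]
The last two terms and the contribution of $w_1$ are $O(\ell^{-3})$. For each packet, \eqref{pk1} gives
\[
\int_T^{2T}\ell^{-2}\big\|\la y/\ell\ra^{-2}\Phi^s\big\|_{H^1}dt\lesssim\int_T^{2T}\min\big(\ell^{-2},|t-s|^{-2}\big)dt\lesssim T^{-\alpha},
\]
and the amplitudes are summable. This proves the first claim. Proposition \ref{p:lin} then gives $\|\eta'\|_{\cX_{0.48}}\lesssim T_0^{-0.013}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: Existence.} By Lemmas \ref{l:window} and \ref{l:source}, our map sends $\mathcal K$ into itself. Its image is relatively compact by the Arzel\`a--Ascoli theorem. Indeed, $\bp'$ and $\gamma'$ are uniformly Lipschitz on bounded intervals, $\eta'$ is bounded in $L^\infty_tH^1$, and $\partial_t\eta'$ is bounded in $L^\infty_tH^{-1}$ on bounded sets.

The map is also continuous. Along a convergent sequence in $\mathcal K$, the functions $w$ and $X$ converge locally uniformly with bounded $H^1$ norms, and $\theta$ converges weak-$*$. By Lemma \ref{l:K}, $\omega$ and $\mathbf r$ then converge pointwise and boundedly. So $\bp'$, $\gamma'$ and $q'$ converge. The source $F$ converges in distributions. Hence every limit point of $\eta'$ lies in $\cX_{0.48}$ and solves the limiting equation \eqref{lin}, and such a solution is unique.

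The Schauder--Tychonoff theorem now gives a fixed point. There $q'=q$ forces $\bp_j(t_{j+1})=0$. So $\bp=\bp_j$ on each $I_j$, and \eqref{kin} and \eqref{bmu} hold on $[T_0,\infty)$. The equation $\eta'=\eta$ is \eqref{Xeq}. By Proposition \ref{p:mod},
\begin{equation}\label{final}
u=e^{i\gamma}\mathcal G\big(\cT(Q+bZ_5+\mu Z_6)+w+w_1+\Psi+\eta\big)
\end{equation}
is a solution of \eqref{NLS} in $C([T_0,\infty);H^1)$.

\textbf{Step 2: Asymptotics.} As $t\to\infty$, the quantities $\bp$, $\mu$, $v_0$, $h$, $\|w_1\|_{H^1}$ and $\|\eta\|_{H^1}$ tend to zero. So the first two terms of \eqref{final} give the first two terms of \eqref{decomp}.

Apart from a term that tends to zero, $e^{i\gamma}\mathcal G\Phi^s$ is a sum of two functions $\chi_\pm(x-z_0)e^{it\partial_x^2}\psi_\pm$ with $\widehat\psi_\pm\in C_c^\infty(\R\setminus\{0\})$. Since $z_0=o(t)$, such a function is asymptotic in $H^1$ to the free wave whose data have Fourier transform $1_{\pm\xi>0}\widehat\psi_\pm$. By \eqref{pk1} and \eqref{sums} we may sum over all packets. Thus
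\[
e^{i\gamma}\mathcal G\Psi-e^{it\partial_x^2}u_+\to0\ \text{ in }H^1,\qquad\|u_+\|_{H^1}\lesssim T_0^{-0.02}.
\]
This proves \eqref{decomp}. All the errors are uniformly small when $T_0$ is large.

\textbf{Step 3: Spatial decay.} Fix $t$, let $R$ be large, and put $T=R^{1/2}$. At time $T$, the function $\eta$ and the packets with $s_{j,i}\ge T$ have total norm $O(T^{-0.02})$. The sum $u_1$ of the other terms in \eqref{final} satisfies $\|xu_1\|\lesssim T$, by \eqref{pk1} and \eqref{wb}. So $\|u(T)\|_{L^2(|x|\ge R)}\lesssim R^{-0.01}$.

As $u$ is bounded in $H^1$, the mass weighted by $1-\chi(x/R)$ changes by $O(T/R)$ between the times $t$ and $T$. Hence $\|u(t)\|_{L^2(|x|\ge2R)}\lesssim R^{-0.01}$, and $|x|^\sigma u(t)\in L^2$ for $\sigma<1/100$.
\end{proof}

\end{document}
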